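# Negatively pinched Kähler manifolds without bounded holomorphic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we construct a complete simply connected Kähler manifold of complex dimension $n$, with sectional curvature between two negative constants, on which every bounded holomorphic function is constant. The same holds for holomorphic functions of sufficiently small exponential growth.

## 1. Introduction

Let $M$ be a complete simply connected Kähler manifold whose sectional curvature lies between two negative constants. A conjecture going back to Wu, Greene–Wu and Yau ([W], [GW], [Y, Problem 38]) asserts that $M$ carries a nonconstant bounded holomorphic function. A stronger form asserts that $M$ is biholomorphic to a bounded domain [WY2, Conjecture 4.3].

**Previous results.** Such an $M$ is Stein [GW] and has many bounded harmonic functions [A, Su]. Its Bergman, Kobayashi and Kähler–Einstein metrics are equivalent to the given metric [WY1]. Bland [B] obtained bounded holomorphic functions under additional asymptotic hypotheses. A proof of the conjecture for $n\ge3$ was announced in [CS] and withdrawn; see [O2, §1.1].

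The strongest negative results are in two preprints of OpenAI from September 2026.

- [O1] constructs a negatively pinched threefold that is not biholomorphic to a bounded domain. It fibres over the ball in $\mathbb C^2$, so it has nonconstant bounded holomorphic functions.
- [O2] constructs, in one sufficiently large dimension, an example with curvature at most $-1$ and only constant bounded holomorphic functions. Its curvature is unbounded below, and that paper explicitly leaves the two-sided question aside.

We disprove the two-sided conjecture in every dimension $n\ge2$. For $n=1$ it is true, by uniformization.

**Theorem.** *For every $n\ge2$ there are a complete simply connected Kähler manifold $M$ of complex dimension $n$ and constants $C,\varepsilon>0$ with the following properties.*

1. *All real sectional curvatures of $M$ lie in $[-C,-1/C]$.*
2. *Every holomorphic function $f$ on $M$ with $|f|=O(e^{\varepsilon r})$ is constant. Here $r$ is the distance from a fixed point.*

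In particular, the Carathéodory pseudometric of $M$ vanishes identically. The case $n=2$ also disproves the bounded-domain conjecture for surfaces, which [O1] does not treat. We make no claim about universal covers of compact manifolds.

**The idea.** We adapt Glutsyuk's counterexample to simultaneous uniformization [G]. He uses a fibred domain of Berndtsson and Ransford [BR], in which logarithmic poles of a weight make the fibres over two convergent sequences parabolic. On each family of special fibres, a hypothetical holomorphic map must satisfy a differential equation. The identity theorem propagates the equations, and they are incompatible. Sibony [Si] earlier used thin sets of large fibres to constrain bounded functions.

Our curvature bound excludes parabolic curves, so we truncate the poles. The special fibres are then large but finite, and they only force a derivative of $f$ to be small. We arrange that the metric is *exactly* complex hyperbolic near the rim of each large fibre, on a region whose size does not depend on the truncation. We can therefore graft new copies of the construction there and iterate. The resulting tree forces an exact differential equation along a disc. Two incompatible families of discs then finish the proof, as in [G].

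The metrics on the pieces are of Calabi's type [C]. Pinching results for related disc bundles appear in [HCW] and [O1]. We prove the criterion we need directly.

## 2. Notation and sampling

Put $m=n-1$. Let $\mathbb B^d$ be the unit ball of $\mathbb C^d$, let $\mathbb D=\mathbb B^1$, and let $\mathbb B=\mathbb B^n\subset\mathbb C_z\times\mathbb C^m_w$. Write $\mathcal L\Phi=\sum\Phi_{i\bar j}\,dx_i\,d\bar x_j$. On any ball put
$$t(x)=-\log(1-|x|^2),\qquad G_0=\mathcal Lt .$$
On $\mathbb D$ we have $G_0=\lambda|dz|^2$ with $\lambda=e^{2t}$. The function $t$ is 2-Lipschitz for $G_0$, and $d_{G_0}(0,x)\le1+t(x)$.

Let $\phi_a$ be the involutive automorphism of the ball exchanging $0$ and $a$. By [R, §2.2], the singular values of $\phi_a'(0)$ are at least $1-|a|^2$, and
$$1-|\phi_a(u)|^2=\frac{(1-|a|^2)(1-|u|^2)}{|1-\langle u,a\rangle|^2}.\tag{1}$$
The function $\varrho(a,x)=|\phi_a(x)|=\tanh d_{G_0}(a,x)$ is a metric. By (1), $\varrho(a,x)\le\frac12$ implies $|t(a)-t(x)|\le\log3$.

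For $\sigma>0$, a *$\sigma$-net* is a maximal subset of $\{t\ge\sigma\}$ whose points have mutual $\varrho$-distance at least $1/72$. Fix $\delta=1/200$. The closed $\varrho$-balls of radius $\delta$ about the points of a net are disjoint and form a locally finite family.

The following sampling estimate is of a standard kind.

**Lemma 1.** *Let $E\subset\mathbb B^d$ be a $\sigma$-net and let $\omega=\min(1,e^{-2(t-\sigma)})$. If $h:\mathbb B^d\to\mathbb C^m$ is holomorphic and $|h|=O(e^{2t})$, then*
$$|h(0)|\le\sup_{\mathbb B^d}\omega|h|\le18\sup_E\omega|h| .$$

*Proof.* Let $N=\sup\omega|h|<\infty$. By the maximum principle, $N$ is also the supremum over $\{t\ge\sigma\}$. For $x$ in this set, the map $k=\omega(x)\,h\circ\phi_x$ is bounded by $9N$ on $\{|u|\le\frac12\}$. The Schwarz lemma gives $|k(u)-k(0)|\le36N|u|$ there. By maximality, some $a=\phi_x(u)\in E$ has $|u|<1/72$. Hence
$$\omega(x)|h(x)|\le N/2+9\,\omega(a)|h(a)|.$$
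Take the supremum over $x$. ∎

## 3. A curvature criterion

In a unitary frame of a Kähler metric, define a quadratic form on Hermitian matrices by
$$\mathcal N(\Xi)=-\sum R_{i\bar jk\bar l}\,\Xi_{ij}\Xi_{kl}.$$
Call the metric *$C$-pinched* if $C^{-1}|\Xi|^2\le\mathcal N(\Xi)\le C|\Xi|^2$ everywhere, where $|\Xi|^2=\operatorname{tr}\Xi^2$. For $G_0$ we have $\mathcal N(\Xi)=(\operatorname{tr}\Xi)^2+|\Xi|^2$.

Orthonormal real vectors with complex components $\xi,\xi'$ span a plane of curvature $-\frac12\mathcal N(\Xi)$, where $\Xi=i(\xi\xi'^*-\xi'\xi^*)$ and $2\le|\Xi|^2\le4$. So a $C$-pinched metric has sectional curvature in $[-2C,-1/C]$.

Let $\varphi$ and $\theta>0$ be smooth real functions of one complex variable $z$, with $\alpha=\varphi_{z\bar z}>0$. On $\{e^{\varphi(z)}|w|^2<1\}$ consider
$$\widehat G=\theta|dz|^2+\mathcal LF,\qquad F=-\log(1-e^{\varphi}|w|^2).\tag{2}$$
Put
$$\ell=\log(\theta/\alpha),\qquad\kappa=(\log\theta)_{z\bar z},\qquad\mathcal E=|\ell_{z\bar z}|+|\ell_z|^2 .$$
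Under a holomorphic change of $z$, each of $\alpha,\theta,\kappa,\mathcal E$ transforms as a coefficient of $|dz|^2$.

**Lemma 2.** *Suppose that $\alpha\le\theta\le C\alpha$, that $|\kappa|+\mathcal E\le C\theta$, and that*
$$\kappa-\frac{\alpha^2}{\theta}-\beta\mathcal E+\beta^3\theta\ge\frac\theta C\qquad\text{for all }\beta\in[0,1].\tag{3}$$
*Then $\widehat G$ is a $C'$-pinched Kähler metric, where $C'$ depends only on $C$ and $n$.*

*Proof.* Fix a point. Let $\tau\ge0$ be the value of $e^F-1$ there, regarded as a constant, and put $g=\theta+\tau\alpha$. Choose the coordinate $z$ so that the point lies over $0$, with $g(0)=1$ and $g_z(0)=0$. Define the following numbers, all evaluated at $0$:
$$q=\alpha,\qquad\beta=\tau q,\qquad b=(1+\tau)q,\qquad k=(\log g)_{z\bar z},\qquad\gamma=(\log(\alpha/g))_z .$$
Then $\theta(0)=1-\beta$, $0\le\beta\le b$, and $1/C\le b\le1$. From $g=\theta(1+\tau e^{-\ell})$ we get
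$$k=\kappa-\beta\ell_{z\bar z}+\beta(1-\beta)|\ell_z|^2,\qquad\gamma=-(1-\beta)\ell_z.\tag{4}$$
In particular, $k$ and $\gamma$ are bounded in terms of $C$.

Multiplying $w$ by the exponential of a polynomial in $z$ removes the pure Taylor terms of $\varphi$ of degree at most three. Thus we may assume
$$\varphi=q|z|^2\bigl(1+\operatorname{Re}(\gamma z)\bigr)+O(|z|^4).$$
After a unitary change of $w$, the point is $(0,w_0)$ with $w_0=\sqrt{\tau/(1+\tau)}\,e_1$. Introduce $u$ by $w=\phi_{w_0}(-u)$, and let $J=|w|^2/(1-|w|^2)$. By (1), $t(w)-t(u)$ is pluriharmonic and
$$J=\tau+\sqrt{\tau(1+\tau)}\,(u_1+\bar u_1)+\tau|u_1|^2+(1+\tau)|u|^2+O(|u|^3).$$
Expanding in $\varphi$ gives $F=t(w)+\varphi J+\frac12\varphi^2J(1+J)+O(|z|^6)$. So, up to terms of order five, $\widehat G$ has the potential
$$\Phi=\psi(z)+t(u)+\varphi\cdot(J-\tau)+\tfrac12\beta b|z|^4,\qquad\text{where }\psi_{z\bar z}=g .$$

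The complex Hessian of $\Phi$ at the origin is the identity. Therefore
$$-R_{i\bar jk\bar l}=\Phi_{i\bar jk\bar l}-\sum_p\Phi_{ik\bar p}\Phi_{\bar j\bar lp}.$$
The part of $\Phi$ of bidegree $(2,1)$ is $\sqrt{\beta b}\,zu_1\bar z$. It follows that $-R_{i\bar jk\bar l}=\Pi_{i\bar jk\bar l}$, where $\Pi$ is the part of bidegree $(2,2)$ minus $\beta b|zu_1|^2$. Explicitly,
$$\Pi=\tfrac12|u|^4+|z|^2\Bigl(b|u|^2+\beta(1-b)|u_1|^2+\sqrt{\beta b}\operatorname{Re}(\gamma z\bar u_1)+\tfrac14(k+2\beta b)|z|^2\Bigr).$$

A product of Hermitian forms with matrices $H_1,H_2$ contributes
$$2\operatorname{tr}(H_1\Xi)\operatorname{tr}(H_2\Xi)+2\operatorname{tr}(H_1\Xi H_2\Xi)$$
to $\mathcal N(\Xi)$. Write $\Xi=\begin{pmatrix}y&\mu^*\\ \mu&U\end{pmatrix}$, with $y\in\mathbb R$ and $\mu\in\mathbb C^m$. Then
$$\begin{aligned}\mathcal N(\Xi)={}&(\operatorname{tr}U)^2+|U|^2+2y\bigl(b\operatorname{tr}U+\beta(1-b)U_{11}\bigr)+(k+2\beta b)y^2\\&+2b|\mu|^2+2\beta(1-b)|\mu_1|^2+4\sqrt{\beta b}\,y\operatorname{Re}(\gamma\bar\mu_1).\end{aligned}$$
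Completing squares and using $b-\beta=q$, we obtain
$$\begin{aligned}\mathcal N(\Xi)={}&(\operatorname{tr}U+by)^2+\bigl|U+\beta(1-b)y\,e_1e_1^*\bigr|^2\\&+2\bigl|\sqrt b\,\mu+\sqrt\beta\,\gamma y\,e_1\bigr|^2+2\beta(1-b)|\mu_1|^2+Qy^2,\end{aligned}\tag{5}$$
where
$$Q=k-2\beta|\gamma|^2-q^2+\beta^2b(2-b).$$

By (4), $k-2\beta|\gamma|^2\ge\kappa-\beta\mathcal E$. Also $q^2\le\alpha^2/\theta$ and $b(2-b)\ge\beta$. Hence (3) gives
$$Q\ge\kappa-\beta\mathcal E-\frac{\alpha^2}\theta+\beta^3\ge\frac{1-\beta}C+\beta^4 .$$
The right side has a positive minimum on $[0,1]$. Since $b\ge1/C$ and all coefficients in (5) are bounded, $\mathcal N(\Xi)$ controls $y^2$, and then $|U|^2$ and $|\mu|^2$. The upper bound on $\mathcal N$ is immediate from (5). ∎

## 4. The building block

Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. In this section $0<\eta\le\delta/2$ is a parameter. **Constants are independent of $\eta$ unless they carry the subscript $\eta$.**

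We first construct a truncated logarithmic pole.

**Lemma 3.** *There are constants $\nu,\epsilon_0\in(0,1)$ and $C$ with the following property. For each $\eta$ there is a smooth radial function $W(\zeta)$ on $\mathbb D$, supported in $\{|\zeta|<\delta\}$, with $W(0)=\nu\log(2\eta)$. With the notation*
$$R=\sqrt{\eta^2+|\zeta|^2},\qquad\alpha=\lambda+W_{\zeta\bar\zeta},\qquad c=\eta^2+\nu/4,\qquad Z=\sqrt c\,\zeta/\eta,$$
*it satisfies, on $\{|\zeta|\le\delta\}$:*

- (a) *$|W-\nu\log R|\le C$ and $C^{-1}\le\alpha/(1+\eta R^{-3})\le C$;*
- (b) *$|\nabla^jW|+|\nabla^j\log\alpha|\le CR^{-j}$ for $j=1,2$;*
- (c) *$t(\zeta)+W(\zeta)=W(0)+t(Z)$ for $|Z|\le\epsilon_0$.*

*Proof.* Put $W_1=\nu\chi(|\zeta|/\delta)\log(\eta+R)$. A direct computation gives
$$\bigl(\log(\eta+R)\bigr)_{\zeta\bar\zeta}=\frac{\eta}{4R^3}.$$
On $\{\delta/2\le|\zeta|\le\delta\}$, the derivatives of $W_1$ up to order four are $O(\nu)$, uniformly in $\eta$. Fix $\nu$ so that $|(W_1)_{\zeta\bar\zeta}|\le\frac12$ there. Since $|\nabla^jR|\le CR^{1-j}$, the function $W_1$ satisfies (a) and (b).

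To obtain (c), put $\xi=\zeta/\eta$. For $|\xi|\le1$ let
$$\Upsilon=W_1(0)+t(Z)-t(\zeta)-W_1(\zeta)=\log\frac{1-\eta^2|\xi|^2}{1-c|\xi|^2}-\nu\log\frac{1+\sqrt{1+|\xi|^2}}2 .$$
Its $\xi$-derivatives are bounded uniformly in $\eta$, and $\Upsilon=O(|\xi|^4)$ by the choice of $c$. Hence $W_2=\chi(|\xi|/\epsilon_1)\Upsilon$ satisfies $(W_2)_{\xi\bar\xi}=O(\epsilon_1^2)$. On the other hand, $(W_1)_{\xi\bar\xi}\ge\nu/12$ for $|\xi|\le1$.

Fix $\epsilon_1\in(0,1)$ so that $|(W_2)_{\xi\bar\xi}|\le\nu/24$, and set $W=W_1+W_2$. On the support of $W_2$ we have $\eta\le R\le2\eta$, and the $\zeta$-derivatives of $W_2$ of order $j\le4$ are $O(\eta^{-j})$. So (a) and (b) persist, and (c) holds with $\epsilon_0=\epsilon_1\sqrt\nu/4$. ∎

**Proposition 4.** *There is a constant $s\in(0,\epsilon_0^2/6)$ with the following property. For every $\eta$ and every $T\ge12$ there are a smooth function $\varphi$ on $\mathbb D$, a complete Kähler metric $G$ on*
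$$\Omega_T=\{(z,w)\in\mathbb D\times\mathbb C^m:\ e^{\varphi(z)}|w|^2<1\},$$
*a number $T'\ge T+4$, and a $T'$-net $E\subset\mathbb D$ satisfying (B1)–(B5). The constant $C_\eta$ is independent of $T$.*

- **(B1)** *$G$ is $C_\eta$-pinched.*
- **(B2)** *Where $t(z)\le T$, we have $\varphi=t$ and $G=G_0$.*
- **(B3)** *Along $w=0$ we have $G=\theta|dz|^2+e^\varphi|dw|^2$, with $\theta\le C_\eta\lambda$ and $\varphi\le t+C_\eta$.*
- **(B4)** *For $a\in E$, we have $\varphi(a)\le T+51+\nu\log\eta+(t(a)-T')$.*
- **(B5)** *For $a\in E$ there is a fibrewise linear biholomorphism $j_a$ from $\{(Z,v)\in\mathbb B:|Z|<\epsilon_0\}$ onto the part of $\Omega_T$ over a disc contained in $\Delta_a=\{\varrho(\cdot,a)\le\delta\}$. It satisfies*
$$j_a^*G=G_0\quad\text{on}\quad O=\{(Z,v)\in\mathbb B:1-|v|^2<s\}.$$
*Moreover $j_a(0,v)=(a,e^{-\varphi(a)/2}v)$, and this map pulls $G$ back to the metric $G_0$ of $\mathbb B^m$.*

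It is essential that $s$ and the constant $51$ do not depend on $\eta$.

*Proof.* Let $A=S\eta^{-2-\nu}$, where the constant $S\ge1$ is chosen in Step 2. Put $L=20\log A$ and $T'=T+2L+4$.

**Step 1: radial data.** We enlarge the base metric by the factor $A$ while increasing the weight by only a bounded amount.

Let $\Lambda$ be the convolution of $\frac1{20}\min(\max(x,0),L)$ with a smooth probability density that is supported in $[0,2]$ and bounded by $1$. Then
$$0\le\Lambda'\le\tfrac1{20},\qquad|\Lambda''|\le\tfrac1{20},\qquad\Lambda=0\ \text{ for }x\le0,\qquad\Lambda=\log A\ \text{ for }x\ge L+2 .$$
Put $\Lambda_2(t)=\Lambda(t-T)$ and $\Lambda_1(t)=\Lambda(t-T)-\Lambda(t-T-L)$. Both take values in $[0,\log A]$. On $[T,T+2L]$ we have
$$\Lambda_1(t)\ge\tfrac1{20}\min(t-T,\,T+2L-t)-\tfrac1{10}.$$
Hence
$$\int_0^{T'}e^{-\Lambda_1}\,dt\le T+40e^{1/10}+4\le T+49 .$$

Define $\varphi_0(t)$ by
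$$\varphi_0(0)=0,\qquad\varphi_0'(t)=\frac1{e^t-1}\int_0^te^{x-\Lambda_1(x)}\,dx .$$
Then $0\le\varphi_0'\le1$, and $\varphi_0=t$ for $t\le T$. Also $\varphi_0'+(1-e^{-t})\varphi_0''=e^{-\Lambda_1}$, so
$$\bigl(\varphi_0+(1-e^{-t})\varphi_0'\bigr)'\le e^{-\Lambda_1}+e^{-t}.$$
Integrating over $[0,T']$ and then using $\varphi_0'\le1$ gives
$$\varphi_0(t)\le T+50+(t-T')\qquad(t\ge T').\tag{6}$$

For any function $h(t(z))$ we have $h_{z\bar z}=(h'+|z|^2h'')\lambda$ and $|h_z|^2\le(h')^2\lambda$. So the data $\varphi=\varphi_0(t)$ and $\theta=\lambda e^{\Lambda_2}$ have $\alpha=\lambda e^{-\Lambda_1}$ and $\ell=\Lambda_1+\Lambda_2$. Since $|\ell'|,|\ell''|\le\frac3{20}$,
$$\mathcal E\le\lambda/3,\qquad|\kappa-2\lambda|\le\lambda/10,\qquad\alpha^2/\theta\le\lambda .$$
Thus $\alpha\le\theta$, and the left side of (3) is at least $\lambda/2$.

**Step 2: inserting the poles.** Choose a $T'$-net $E$ and put
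$$\varphi=\varphi_0(t)+\sum_{a\in E}W\circ\phi_a,\qquad\theta=\lambda\exp\Bigl(\Lambda_2(t)+\sum_{a\in E}W\circ\phi_a\Bigr).$$
These agree with the radial data outside the disjoint discs $\Delta_a$. On $\Delta_a$ we have $t>T+2L+2$, so $\Lambda_1=0$ and $\Lambda_2=\log A$. In the coordinate $\zeta=\phi_a(z)$, therefore,
$$\theta=A\lambda e^W,\qquad\alpha=\lambda+W_{\zeta\bar\zeta},\qquad\kappa=\lambda+\alpha .$$
Lemma 3 gives
$$\theta\ge C^{-1}S\eta^{-2},\qquad C^{-1}\eta R^{-3}\le\alpha\le C\eta^{-2},\qquad\mathcal E\le CR^{-2}.$$
So we can fix $S$, independently of $\eta$ and $T$, such that $\theta\ge2\alpha$ and $\alpha^2\theta\ge\mathcal E^3$. The arithmetic–geometric mean inequality gives
$$\frac\alpha4+\frac\alpha4+\beta^3\theta\ge3\beta\Bigl(\frac{\alpha^2\theta}{16}\Bigr)^{1/3}\ge\beta\mathcal E .$$
Hence the left side of (3) is at least $\lambda$ on $\Delta_a$.

On all of $\mathbb D$, the ratios $\theta/\lambda$ and $\alpha/\lambda$ are bounded above and below by positive constants depending only on $\eta$. Likewise $|\kappa|+\mathcal E\le C_\eta\lambda$. By Lemma 2, the metric $\widehat G$ of (2) is $C_\eta$-pinched.

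Since $e^\varphi|w|^2$ is plurisubharmonic, $\mathcal LF\ge|\partial F|^2$. The exhaustion $t(z)+F$ thus has bounded gradient, so $\widehat G$ is complete. Properties (B2) and (B3) hold for $\widehat G$ by construction, and (B4) follows from (6).

**Step 3: making the rims standard.** On $\Delta_a$ the function $\varphi_0(t(z))-t(\zeta)+W(0)$ is harmonic. Write it as $2\operatorname{Re}H_a$, with $H_a$ holomorphic and $H_a(a)=\varphi(a)/2$. By Lemma 3(c),
$$\varphi=2\operatorname{Re}H_a+t(Z)\qquad\text{for }|Z|<\epsilon_0 .$$
The coordinates $Z$ and $v=e^{H_a}w$ therefore define the map $j_a$. In these coordinates $F=t(Z,v)-t(Z)$. Using Lemma 3(c) again to compute $\theta$, we find $j_a^*\widehat G=G_0+\mathcal L\Psi$, where
$$\Psi_{Z\bar Z}=\frac{2^\nu S/c}{(1-\eta^2|Z|^2/c)(1-|Z|^2)}-\frac1{(1-|Z|^2)^2}.$$
Since $c\ge\max(\eta^2,\nu/4)$, we can take $\Psi=\sum_{j\ge1}\psi_j|Z|^{2j}$ with $|\psi_j|\le C$, uniformly in $\eta$, $T$ and $a$.

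For small $s$, replace $\Psi$ by
$$\Psi_s=\Bigl(1-\chi\Bigl(\frac{1-|v|^2}{2s}\Bigr)\Bigr)\Psi .$$
Do this for every $a\in E$ and call the resulting form $G$. The change is supported in $\{1-|v|^2\le2s\}$, where $|Z|^2<2s$. So $G$ is smooth on $\Omega_T$, and (B2)–(B4) are unaffected. Since $\Psi_s$ vanishes on $O$ and on $\{Z=0\}$, (B5) holds.

It remains to control $G$ at a point $x=(Z_0,v_0)$ with $1-|v_0|^2\le2s$. Write $\phi_x=(X_1,X_2)$ and $k=\phi_{v_0}\circ X_2$. Then $k(0)=0$, so $|k|\le\frac12$ on $\frac12\mathbb B$. By (1), on $\frac12\mathbb B$,
$$|X_1|^2<1-|X_2|^2=(1-|v_0|^2)\frac{1-|k|^2}{|1-\langle k,v_0\rangle|^2}\le6s .$$
Apply the Cauchy estimates to $X_1$ and $k$. They show that $X_1/\sqrt s$ and $(1-|X_2|^2)/s$ are uniformly bounded in $C^4(\frac14\mathbb B)$. Consequently
$$\|\Psi\circ\phi_x\|_{C^4(\frac14\mathbb B)}+\|\Psi_s\circ\phi_x\|_{C^4(\frac14\mathbb B)}\le Cs .$$
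Thus, in the chart $\phi_x$, both $\widehat G$ and $G$ differ from $G_0$ by $O(s)$ in $C^2$. We can therefore fix $s$, depending only on $n$, so that at all such points $G$ is $(2n+2)$-pinched and $G\ge\frac12\widehat G$. This proves (B1) and completeness. ∎

## 5. The manifold

Put $\sigma=\log(4/s)$ and choose a $\sigma$-net $P\subset\mathbb B^m$. Since $s$ and $\nu$ are independent of $\eta$, we can now **fix** $\eta$ so small that
$$18^2e^{2\sigma+32}\,\eta^{\nu/2}\le\tfrac14.\tag{7}$$

### Grafting

Let $\Sigma_T=\{(z,w)\in\mathbb B:t(z)\ge T-1\}$. A *$T$-socket* in a Kähler $n$-manifold $X$ is a holomorphic isometric embedding $\iota$ into $X$ of a neighbourhood of $\Sigma_T\cup(\mathbb D\times\{0\})$ in $(\mathbb B,G_0)$, such that $\iota(\Sigma_T)$ is closed. Its *body* is $\iota(\Sigma_T)$ and its *core* is $\iota(\mathbb D\times\{0\})$. A family of sockets is *admissible* if the bodies form a locally finite family and each body misses the bodies and cores of the other sockets.

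To *graft* at $\iota$, delete $\iota(\{t(z)\ge T\})$ from $X$. Then attach the part $\{t(z)>T-1\}$ of a copy of $\Omega_T$, identifying the collar $\{T-1<t(z)<T\}$ with its image under $\iota$. We call this copy a *block*. By (B2), the complex structures and metrics agree on the collar.

The map $(z,w)\mapsto(z,e^{(t(z)-\varphi(z))/2}w)$ is a diffeomorphism $\mathbb B\to\Omega_T$, equal to the identity where $t(z)\le T$. Hence grafting at an admissible family produces a Kähler manifold diffeomorphic to $X$.

### Sockets in a block

For $p\in P$, formula (1) shows that
$$\Gamma_p(z,w)=\Bigl(\frac{\sqrt{1-|p|^2}\,z}{1-\langle w,p\rangle},\ \phi_p(w)\Bigr)$$
is an automorphism of $\mathbb B$. The tube $\mathbb B\cap\{|w|<\delta\}$ contains $\Sigma_{12}$, because $e^{-11}<\delta^2$. Its images under the maps $\Gamma_p$ are disjoint and locally finite. They lie in $O$, since $1-|v|^2\le3s/4$ on them.

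By (B5), the maps $j_a\circ\Gamma_p$, for $a\in E$ and $p\in P$, form an admissible family of 12-sockets in $\Omega_T$. Their bodies and cores lie in $\{t(z)>T\}$. Their bodies miss the zero section $\{w=0\}$ and every fibre $\{z=a\}$ with $a\in E$.

### Sockets in the ball

Let $\mathcal X=\{(1/k_1,\dots,1/k_m):k_1,\dots,k_m\in\mathbb Z_{>0}\}$. Consider two families of complex lines through the origin:
$$\mathcal F_+=\{\mathbb C\,(1,x):x\in\mathcal X\},\qquad\mathcal F_-=\{\mathbb C\,(1,ix):x\in\mathcal X\}.$$
Every point of the set $\mathcal F_+\cup\mathcal F_-\subset\mathbb P^m$ is isolated in that set. So these points have pairwise disjoint neighbourhoods.

Enumerate the lines, and let $U_j$ be a unitary map taking the $z$-axis to the $j$-th line. Choose $T_j\ge12+j$ so large that $U_j(\Sigma_{T_j})$ lies in the cone over the $j$-th neighbourhood. The maps $U_j$ form an admissible family of $T_j$-sockets in $\mathbb B$. Their bodies miss $\frac12\mathbb B$.

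### Construction of $M$ and proof of part 1

Start with $M_0=\mathbb B$, and graft at all the $U_j$ to obtain $M_1$. For $k\ge1$, obtain $M_{k+1}$ by grafting at all sockets of the blocks just added to $M_k$. Let $M_k^\circ$ be $M_k$ with the sets to be deleted at the next step removed. Then $M_k^\circ$ is an open Kähler submanifold of $M_{k+1}^\circ$. Define
$$M=\bigcup_kM_k^\circ .$$

*Topology.* Each $M_k$ is diffeomorphic to $\mathbb B$. We have $\Sigma_T\cong[T-1,\infty)\times S^1\times\mathbb B^m$, with first coordinate $t(z)$. Reparametrizing that coordinate in each body shows that $M_k^\circ$ is diffeomorphic to $M_k$. Thus $M$ is an increasing union of simply connected open sets, and is simply connected.

*Curvature.* Locally, $M$ is isometric to $\mathbb B$ or to some $\Omega_T$. The constant in (B1) is independent of $T$, so the sectional curvature of $M$ lies between two negative constants.

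*Completeness.* Cut every collar along its middle level $t(z)=T-\frac12$. This assigns each point of $M$ to a block or to the initial ball. Crossing half a collar takes length at least $\frac14$. So, in the corresponding complete manifold $\Omega_T$ or $\mathbb B$, the point has distance at least $\frac14$ from everything that was discarded. Every unit-speed geodesic in $M$, from any starting point, therefore exists for time at least $\frac15$. Hence $M$ is complete. ∎

## 6. Proof of part 2

Let $B$ be a block grafted at a socket $\iota$. Use $\iota$ where $t(z)<T$, and the inclusion of the block where $t(z)>T-1$. Together they map a neighbourhood of the *whole* zero section of $\Omega_T$ holomorphically and locally isometrically into $M$. Here we use that the core of $\iota$ misses the other bodies, and that the zero section misses the bodies in $B$. Let $o_B\in M$ be the image of the origin.

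The fibres $\{z=a\}$, $a\in E$, of $B$ survive entirely in $M$. Let $B(a,p)$ be the block grafted at the socket $j_a\circ\Gamma_p$ of $B$. Then $o_{B(a,p)}=j_a(0,p)$. By (B3) and (B5), there is a constant $D\ge1$, the same for all blocks, such that
$$d(o_B,(z,0))\le D(1+t(z)),\qquad d(o_B,j_a(0,v))\le D(1+t(a)+t(v)).\tag{8}$$
Let $T'_*$ be the value of $T'$ for $T=12$, and set
$$\varepsilon=\frac{\log2}{D(1+T'_*)} .$$
In particular, $\varepsilon D\le1$.

Let $f$ be holomorphic on $M$ with $|f|=O(e^{\varepsilon r})$. We use the Cheng–Yau gradient estimate [CY]: on a complete manifold with Ricci curvature bounded below, every harmonic function $u$ satisfies $|\nabla u|(x)\le C\sup_{d(x,y)\le1}|u(y)|$. Holomorphic functions on a Kähler manifold are harmonic, so
$$|\nabla f|=O(e^{\varepsilon r}).\tag{9}$$

For each block $B$ and each $a\in E$, define
$$h_B(z)=\partial_wf(z,0)\in\mathbb C^m\quad(z\in\mathbb D),\qquad f_a(v)=f(j_a(0,v))\quad(v\in\mathbb B^m).$$
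By (8), (9), (B3) and (B5), the Euclidean norms satisfy $|h_B|=O(e^{3t/2})$ and $|\partial f_a|=O(e^{2t})$. The implied constants may depend on $B$ and $a$. So Lemma 1 applies to both maps. For $h_B$ it gives
$$|h_B(0)|\le18\sup_{a\in E}e^{-2(t(a)-T')}|h_B(a)|.\tag{10}$$

By (B5), $|h_B(a)|=e^{\varphi(a)/2}|\partial f_a(0)|$. Since $\Gamma_p(0,w)=(0,\phi_p(w))$, we also have
$$|h_{B(a,p)}(0)|=|\partial(f_a\circ\phi_p)(0)|\ge e^{-t(p)}|\partial f_a(p)| .$$
Lemma 1, applied to $\partial f_a$ and the net $P$, therefore gives
$$|h_B(a)|\le18\,e^{2\sigma}e^{\varphi(a)/2}\sup_{p\in P}e^{-t(p)}|h_{B(a,p)}(0)|.\tag{11}$$

**Vanishing along the tree.** Suppose $B$ has $T=12$. This holds for all blocks except those grafted onto the initial ball. Combining (10), (11), (B4) and (7), we obtain
$$|h_B(0)|\le\tfrac14\sup_{a,p}e^{-(t(a)-T'_*)-t(p)}\,|h_{B(a,p)}(0)|.\tag{12}$$
Let $Y$ be the supremum of $e^{-\varepsilon r(o_B)}|h_B(0)|$ over all blocks with $T=12$. It is finite by (9), because the coordinate frame at $o_B$ is unitary. By (8) and the choice of $\varepsilon$,
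$$\varepsilon\,r(o_{B(a,p)})\le\varepsilon\,r(o_B)+\log2+(t(a)-T'_*)+t(p).$$
So (12) yields $Y\le Y/2$. Hence $Y=0$.

Now let $B$ be a block grafted onto the initial ball. All the blocks $B(a,p)$ have $T=12$, so (11) shows that $h_B$ vanishes on $E$. By Lemma 1, $h_B\equiv0$.

**The two incompatible families.** We have shown that, along each line of $\mathcal F_+\cup\mathcal F_-$ in $\frac12\mathbb B\subset M$, the differential $df$ annihilates the Hermitian orthogonal complement of that line.

For real $x$, the complement of $(1,x)$ is spanned by the vectors $(-x_k,e_k)$. The complement of $(1,ix)$ is spanned by the vectors $(ix_k,e_k)$. Therefore, for $1\le k\le m$,
$$z f_{w_k}-w_kf_z=0\ \text{ on the lines of }\mathcal F_+,\qquad z f_{w_k}+w_kf_z=0\ \text{ on the lines of }\mathcal F_- .$$

A holomorphic function $H$ near $0$ that vanishes on all lines of either family vanishes identically near $0$. Indeed, fix a small $z\ne0$ and apply the one-variable identity theorem successively to $x_1,\dots,x_m$ in $H(z,zx)$, or in $H(z,izx)$.

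So both equations hold on a neighbourhood of the origin. Adding and subtracting them gives $zf_{w_k}=w_kf_z=0$, and hence $df=0$ there. Since $M$ is connected, $f$ is constant. ∎
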